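\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\ts}{\langle s\rangle}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\St}{St}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

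\begin{document}

\begin{center}
{\Large Reduced Whitehead groups over $p$-adic curves\\[2pt]
and two-dimensional local rings}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Abstract}
\begin{quote}\small
A conjecture of Suslin says that $SK_1(D)$ is trivial for every central division algebra $D$ over a field of cohomological dimension three. We prove it for function fields of $p$-adic curves and for finite extensions of the fraction field of $\Z_p[[T]]$. There is no condition on $p$, the period, the index or the roots of unity, so wildly ramified algebras are included. We first treat the henselizations of these fields, where we also compute the index and the reduced norms of wild algebras. We then prove a local--global principle for $SK_1$ by patching polynomial paths of matrices. This step uses Matsukawa's theorem on $K_2$ of algebras over two-dimensional local fields.
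\end{quote}

\section{Introduction}

The subject of this paper is the reduced Whitehead group
$$SK_1(D)=\ker(\Nrd:K_1(D)\to F^*)=SL_1(D)/[D^*,D^*]$$
of a central division algebra $D$ over a field $F$ of one of the following kinds:
\begin{itemize}
\item[(I)] a finite extension of $\Q_p(T)$, that is, the function field of a $p$-adic curve;
\item[(II)] a finite extension of the fraction field of $\Z_p[[T]]$.
\end{itemize}
These fields have cohomological dimension $3$. A conjecture going back to Suslin \cite{Su} predicts that $SK_1$ vanishes over every field of this dimension.

\begin{theorem}\label{main}
If $F$ is of kind {\rm (I)} or {\rm (II)}, then $SK_1(D)=1$ for every central division algebra $D$ over $F$.
\end{theorem}

Equivalently, for $n\ge2$ every matrix in $M_n(D)$ of reduced norm $1$ is a product of elementary matrices.

Wang \cite{Wa} proved the vanishing of $SK_1$ for square-free index and over number fields. In cohomological dimension $2$ it follows from \cite{Ya} and \cite{MS}, and in dimension $4$ Platonov \cite{Pl} found counterexamples. In dimension $3$ it is known for biquaternion algebras by a theorem of Rost \cite[\S17]{KMRT}, for Henselian fields when the index is prime to the residue characteristic \cite{So}, and for two-dimensional local fields \cite{Ma}. The closest earlier result is due to Bhaskhar \cite{Bh}. She treats fields of kind (I) when the period is a prime $\ell\ne p$ and $F$ contains a primitive root of unity of order $\ell^2$. Fields of kind (II) occur in equivariant Iwasawa theory, where the conjecture is needed for the uniqueness statement in the main conjecture (see \cite{La}).

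The paper is arranged as follows.

Section 2 collects general facts. It also states the theorem of Matsukawa \cite{Ma}, which is the only result we use that is so far available only as a preprint.

In section 3 we study $p$-primary Brauer classes over the henselizations of $F$ at valuations of rank one, discrete or not. In section 4 we deduce that every element of $SK_1(D)$ dies over these fields.

Section 5 sets up patching for both kinds of fields.

In section 6 we regard a local trivialization of $u\in SL_1(D)$ as a polynomial path from $1$ to $u$. We glue these paths into one global path of matrices, whose reduced norm is integral away from a few chosen divisors. In section 7 we show that such a path makes $u$ highly divisible in $K_1(D)$, and hence trivial.

We use the following notation. In case (I), $R$ is the ring of integers of the algebraic closure of $\Q_p$ in $F$. In case (II), $R$ is the integral closure of $\Z_p[[T]]$ in $F$. So $R$ is a complete local ring with finite residue field, and we call its maximal ideal $\m$. A {\it model} is a regular integral projective $R$-scheme $X$ with function field $F$ such that $\m\cO_X$ is invertible. It has dimension $2$, and $\m\cO_X$ defines a projective curve $Y\subset X$, possibly non-reduced. Every integral projective $R$-scheme with function field $F$ is dominated by a model \cite{Li}. The $n$-torsion of an abelian group $A$ is written $A[n]$, and its $p$-primary part $A\{p\}$.

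\section{Reduced norms and transfers}

In this section $M$ is a field of characteristic $0$ and $D$ is a central division algebra over $M$ with class $\alpha$. For the standard facts see \cite{Dr}.

A finite extension $L/M$ has a transfer $\tr_{L/M}:K_1(D_L)\to K_1(D)$. It satisfies $\Nrd\circ\tr=N_{L/M}\circ\Nrd$, and $\tr\circ\res$ is the $[L:M]$-th power map. So $SK_1(D)$ is killed by $\ind\alpha$, and it injects into $SK_1(D_L)$ if $[L:M]$ is prime to $\ind\alpha$. It is the product of the groups $SK_1$ of the primary components of $D$. If $L\subset D$, the centralizer of $L$ is Brauer equivalent to $D_L$, and its inclusion in $D$ induces $\tr_{L/M}$.

If $\lambda\in M^*$ is a reduced norm, then $\alpha\cup\lambda=0$ in $H^3(M,\Q/\Z(2))$. We need the following theorems of Merkurjev and Suslin \cite{MS}, where $\ell$ is a prime.
\begin{itemize}
\item If $\ind\alpha=\ell$ and $\alpha\cup\lambda=0$, then $\lambda$ is a reduced norm. Consequently, if $\cd_\ell M\le2$, the reduced norm of every $\ell$-primary algebra is surjective.
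\item If $\mu_\ell\subset M$, then $\Br(M)[\ell]$ is generated by symbols.
\item The group $H^3(M,\mu_n^{\otimes2})$ is the $n$-torsion of $H^3(M,\Q/\Z(2))$.
\end{itemize}

The next lemma is the classical argument of \cite{Wa} and \cite{Ya}.

\begin{lemma}\label{h90}
Let $\ind\alpha>1$ be a power of $\ell$, and let $u\in SL_1(D)$.

(i) Let $E\ne M$ be a subfield of $D$ commuting with $u$. After extending scalars to a field of degree prime to $\ell$, the field $E$ contains a cyclic extension $L/M$ of degree $\ell$. If $\sigma$ generates its Galois group, then
$$[u]=\tr_{L/M}x,\qquad \Nrd x=\sigma(b)/b$$
for some $x\in K_1(D_L)$ and $b\in L^*$. The class $\alpha_L\cup b$ is $\sigma$-invariant.

(ii) Suppose $SK_1(D_L)=1$. If $x\in K_1(D_L)$ and $\Nrd x=\sigma(b)/b$ with $b\in M^*\Nrd(D_L^*)$, then $\tr_{L/M}x=1$.
\end{lemma}

\proof (i) Extend scalars to the fixed field of a Sylow $\ell$-subgroup in the Galois closure of $E$. Take for $x$ the class of $u$ in the centralizer of $L$, and apply Hilbert 90. The invariance follows from $\alpha_L\cup\Nrd x=0$.

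(ii) If $b\in M^*\Nrd y$, then $x=\sigma(y)/y$, and $\tr\circ\sigma=\tr$. \qed

A {\it two-dimensional local field} is a complete discretely valued field whose residue field is a nonarchimedean local field. If a finite extension $E$ splits an algebra $A$, there is a transfer $\theta_E:K_2(E)=K_2(A_E)\to K_2(A)$, and $\Nrd\circ\theta_E$ is the norm map.

\begin{theorem}[{\cite[Theorem 5(1)]{Ma}}]\label{mats}
Let $A$ be a central simple algebra over a two-dimensional local field $\Phi$. Then $SK_1(A)=1$, the map $\Nrd:K_2(A)\to K_2(\Phi)$ is bijective, and $K_2(\Phi)$ is generated by the norms from the finite splitting fields of $A$.
\end{theorem}

In particular $K_2(A)$ is generated by the elements $\theta_E\{a,b\}$.

\section{Wild classes over Henselian fields}

In this section $M$ is the henselization of a field of kind (I) or (II) at a valuation $v$ of rank one which dominates $R$. We assume that $M$ contains a primitive $p$-th root of unity $\zeta$. Let $\cO_M$ be the valuation ring, $\kappa$ the residue field and $\Gamma$ the value group. By \cite{Ab} there are three types:
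\begin{itemize}
\item[(a)] $\Gamma=\Z$, and $\kappa$ is a global field of characteristic $p$;
\item[(b)] $\Gamma\cong\Z^2$, and $\kappa$ is finite;
\item[(c)] $\Gamma$ embeds in $\Q$, and $\kappa$ is algebraic over $\mathbb F_p$.
\end{itemize}
A finite extension of $M$ is again such a field, of the same type. Put
$$\cH(M)=H^3(M,\Q_p/\Z_p(2)),\qquad V_\gamma=\{1-a: v(a)\ge\gamma\},\qquad V_+=\bigcup_{\gamma>0}V_\gamma,$$
and $e=v((\zeta-1)^p)$. For $\gamma>e$ the group $V_\gamma$ consists of $p$-th powers. The Kummer characters of the elements of $V_e$ are exactly the unramified characters killed by $p$. We identify characters and Brauer classes of $\kappa$ with their unramified lifts. Elements of $V_+$ are norms from every unramified extension. In types (b) and (c) the same holds for all units.

\begin{defi}
In type {\rm (a)} fix a uniformizer $\pi$. For $z=\pi^iu$ with $u$ a unit, put $dz=(d\bar u/\bar u,\,i)$ in the two-dimensional $\kappa$-space $\Omega^1_\kappa\oplus\kappa$. In type {\rm (b)} let $dz$ be the class of $v(z)$ in $\Gamma/p\Gamma$. A pair $x,y\in M^*$ is a {\em frame} if $dx,dy$ is a basis.
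\end{defi}

\begin{lemma}\label{coh}
(i) We have $\cd_pM\le3$, so $\cH(M)$ is divisible. In type {\rm (c)}, $\cd_pM\le2$.

(ii) In type {\rm (a)} the map $\eta\mapsto\eta\cup\pi$ is an isomorphism $\Br(\kappa)\{p\}\to\cH(M)$, and $\eta\cup\cO_M^*=0$. In type {\rm (b)}, $\cH(M)\cong\Q_p/\Z_p$.

(iii) If $x,y$ is a frame, every element of $\cH(M)[p]$ equals $\chi\cup x\cup y$ for some $\chi\in H^1(\kappa,\Z/p)$.

(iv) Let $[L:M]=p$. Suppose that $M$ has type {\rm (b)}, or that it has type {\rm (a)} and $L/M$ is not unramified. Then $\cores:\cH(L)\to\cH(M)$ is injective. Hence the kernel of $\res:\cH(M)\to\cH(L)$ is $\cH(M)[p]$.
\end{lemma}

\proof The maximal unramified extension $M^{nr}$ is algebraic over the fraction field of a strictly Henselian local ring of a model. So $\cd_pM^{nr}\le2$ by \cite{GO}. Since $\cd_p\kappa\le1$, we get $\cd_pM\le3$ and
$$H^3(M,\Z/p)=H^1(\kappa,H^2(M^{nr},\Z/p)).$$
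The functor $H^1(\kappa,-)$ is right exact on $p$-torsion modules, and the coefficient module is generated by symbols. Therefore $H^3(M,\Z/p)$ is generated by classes $\cores_{M'/M}(\chi\cup f\cup g)$, where $M'/M$ and $\chi$ are unramified.

In types (b) and (c), $\chi$ kills all units, so $\chi\cup f\cup g$ depends only on $\chi$ and on $v(f)\wedge v(g)\in\Lambda^2\Gamma$. In type (c) it is zero. This holds for all finite extensions of $M$, and (i) follows.

In type (b) we see that $\cH(M)[p]$ is generated by $\chi\cup x\cup y$, where $\chi$ is unramified of order $p$ and $x,y$ is any frame. The reduced norms of the algebra $\chi\cup x$ have values in $\Z v(x)+p\Gamma$. So $y$ is not one of them, and the class is nonzero. This gives (ii) and (iii). Corestriction is surjective on $H^3(-,\Z/p)$ because $\cd_p M\le3$. It is therefore bijective on the $p$-torsion, which gives (iv).

In type (a) the isomorphism in (ii) is Kato's theorem \cite{K2}, as $[\kappa:\kappa^p]=p$. We have $\eta\cup\cO_M^*=0$ because $\eta$ is cyclic and $K_2(\kappa)$ is $p$-divisible. For a frame, $\chi\cup x\cup y=\chi\cup z\cup\pi$ with a unit $z$ such that $\bar z\notin\kappa^p$. Every class in $\Br(\kappa)[p]$ is split by $\kappa^{1/p}=\kappa(\bar z^{1/p})$, so it has the form $\chi\cup\bar z$. This is (iii).

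For (iv), if $L/M$ is totally ramified, the projection formula shows that $\cores$ is the identity of $\Br(\kappa)\{p\}$. Otherwise $L$ has residue field $\kappa^{1/p}$ and $\cores$ sends $\chi\cup\bar z$ to $\chi\cup\bar z^p$. This is the bijection induced by the Frobenius isomorphism $\kappa^{1/p}\to\kappa$. \qed

Write $(x,y)\in\Br(M)[p]$ for the symbol. For $\gamma>0$ let $B_\gamma$ be the group generated by $(V_\gamma,M^*)$. Then $B_\gamma=0$ for $\gamma>e$. Let $v(a),v(b)>0$. The Steinberg relation for $a(1-b)/(1-ab)$ gives
\begin{equation}\label{st}
(1-a,1-b)=(1-ab,-a)+(1-ab,1-b)-(1-ab,1-a).
\end{equation}
Hence $(1-a,1-b)\in B_{v(ab)}$, and
\begin{equation}\label{st2}
(1-a,1-b)\equiv(1-ab,-a)\pmod{B_{v(ab)+\min(v(a),v(b))}}.
\end{equation}

In type (a) the assertion on the index in the next proposition is due to Kato \cite[\S4]{K1}. We need it for non-discrete valuations as well.

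\begin{prop}\label{symbol}
Let $M$ have type {\rm (a)} or {\rm (b)}, and let $\beta\in\Br(M)[p]$, $\beta\notin B_e$. Then $\ind\beta=p$ and $\beta\cup V_+=\cH(M)[p]$.

In type {\rm (b)} every nonzero $\beta\in\Br(M)[p]$ satisfies $\ind\beta=p$ and $\beta\cup M^*=\cH(M)[p]$.
\end{prop}

\proof We first establish two assertions.
\begin{itemize}
\item[(A)] $B_\gamma=(V_\gamma,x)+(V_\gamma,y)$ for every frame $x,y$ and every $\gamma>0$.
\item[(B)] Either $\beta\equiv(x,y)$ modulo some $B_{\gamma'}$, where $x,y$ is a frame, or $\beta\equiv(1-a,y)$ modulo some $B_{\gamma'}$, where $a,y$ is a frame and $0<v(a)<\min(e,\gamma')$.
\end{itemize}

1) In type (a) we use \cite[\S\S4--5]{BK}. For $n\ge1$ there is a surjective homomorphism $\Omega^1_\kappa\oplus\kappa\to B_n/B_{n+1}$ which sends $\bar c\,dz$ to $(1+\pi^nc,z)$. This gives (A).

Since $\kappa$ has $p$-rank one, we have $K_2(\kappa)/p=0$ and every $1$-form is closed. So the description of the graded pieces in \cite{BK} reads as follows. A nonzero class in $\Br(M)[p]/B_1$ is $(u,\pi)$ with $\bar u\notin\kappa^p$. For $0<n<e$, a nonzero class in $B_n/B_{n+1}$ is $(1-\pi^nc,u)$ with $\bar u\notin\kappa^p$ if $p\nmid n$, and is $(1-\pi^nc,\pi)$ with $\bar c\notin\kappa^p$ if $p\mid n$. Here $c,u$ are units. This gives (B).

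2) Let $M$ have type (b). Choose a model on which two functions whose values generate $\Gamma$ have divisors with normal crossings. The local ring at the centre of $v$ then has parameters $x_1,x_2$ whose values form a basis of $\Gamma$. Blowing up the centre replaces them by $x_1,x_2/x_1$ or by $x_1/x_2,x_2$, and keeps the residue field. The union of the successive local rings is the valuation ring \cite{Ab}. So $\cO_M$ is the union of their henselizations $\Lambda$.

A {\it monomial} is an element $\omega x_1^ix_2^j$, where $\omega$ is a root of unity of order prime to $p$. Modulo any power of the maximal ideal of $\Lambda$, an element of $V_+\cap\Lambda$ is a finite product of factors $1-a$, where the $a$ are monomials of distinct values. So $B_\gamma$ is generated by symbols $(1-a,b)$ and $(1-a,1-b)$ with $a,b$ monomials and $v(a)\ge\gamma$, where $v(b)>0$ in the second case.

Apply (\ref{st}) repeatedly to the symbols of the second form. Each step raises $v(ab)$ by at least the initial value of $\min(v(a),v(b))$, so the process ends. We obtain
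$$B_\gamma=(V_\gamma,x_1)+(V_\gamma,x_2)+(V_\gamma,-1).$$
Given a frame $x,y$, there is $\varepsilon>0$ such that $x_1,x_2,-1$ lie in $x^{\Z}y^{\Z}M^{*p}V_\varepsilon$. Thus $B_\gamma\subset(V_\gamma,x)+(V_\gamma,y)+B_{\gamma+\varepsilon}$ for all $\gamma$, and (A) follows.

The group $\Br(M)[p]$ is generated by $(x_1,x_2)$ and the $B_\gamma$. So for (B) we may assume $\beta=(f,x_1)+(g,x_2)$, where $f,g\in V_+\cap\Lambda$ and $x_1,x_2$ are the parameters of $\Lambda$. Put $\gamma=\min(v(f-1),v(g-1))$, so that $\gamma<e$. Only finitely many values of elements of $\Lambda$ are less than $e$. We may therefore choose $f,g\in V_+\cap\Lambda$ with $\gamma$ maximal.

Let $\gamma=v(x_1^ix_2^j)$. Suppose that $p$ divides both $i$ and $j$. Since $\gamma<e$, we could then increase $\gamma$ by multiplying $f$ and $g$ by elements $(1-\omega x_1^{i/p}x_2^{j/p})^p$. So we may assume $p\nmid i$. Using the relation $(1-\omega x_1^ix_2^j,x_1^ix_2^j)=0$ we arrange that $v(f-1)>\gamma$. Then $v(g-1)=\gamma$ by maximality, and $1-g,x_2$ is a frame. This proves (B).

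3) We show that the congruence in (B) can be made an equality. In the first case (A) gives $\beta=(x,y)+(f,y)+(x,g)$ with $f,g\in V_{\gamma'}$. Then $\beta\equiv(xf,yg)$ modulo $B_{2\gamma'}$.

In the second case write $\beta=(1-a,y)+(f,y)+(1-ab,-a)$ with $f,1-ab\in V_{\gamma'}$. By (\ref{st2}),
$$\beta\equiv((1-a)f,\,y(1-b))\pmod{B_{\gamma'+\varepsilon}},\qquad \varepsilon=\min(v(a),\gamma'-v(a)).$$
In both cases the leading terms of the frame do not change, and the gain does not decrease when the step is repeated. After finitely many steps $\gamma'>e$. So $\beta$ is a symbol and has index $p$.

4) If $\beta=(x,y)$, then $\beta\cup V_e=\cH(M)[p]$ by lemma \ref{coh}(iii). Let $\beta=(1-a,y)$. Every element of $V_e$ is $1-ab$ with $v(b)>0$. By (\ref{st2}), $\beta\cup(1-b)=\pm(1-ab)\cup(-a)\cup y$, and lemma \ref{coh}(iii) applies again.

Finally, in type (b) a nonzero element of $B_e$ is $\chi\cup x$ with $\chi$ unramified and $dx\ne0$. The last assertion follows by completing $x$ to a frame. \qed

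In type (a) we call a class {\it tame} if it is split by $M^{nr}$. A tame $p$-primary class is $\tau=\tau_0+\chi\cup\pi$, with $\tau_0\in\Br(\kappa)\{p\}$ and $\chi\in H^1(\kappa,\Q_p/\Z_p)$. Both groups are divisible, and $\tau\cup V_+=0$. Put
$$c=\ord\chi,\qquad d=\ind(\tau_0)_{\kappa(\chi)}.$$
By \cite[\S5]{JW} the division algebra of $\tau$ has degree $cd$, has ramification index $c$, and contains an unramified maximal subfield. We identify $\cH(M)$ with $\Br(\kappa)\{p\}$, and write $\chi_P$ for the restriction of $\chi$ to the completion of $\kappa$ at a place $P$.

\begin{defi}
Let $M$ have type {\rm (a)} and let $\alpha\in\Br(M)\{p\}$. We denote by $w=w(\alpha)$ the least integer $w\ge0$ such that $\tau=p^w\alpha$ is tame. The letters $\tau_0,\chi,c,d$ refer to this class $\tau$.
\end{defi}

\begin{prop}\label{index}
Let $\alpha\in\Br(M)\{p\}$. In type {\rm (b)}, if $\alpha$ has period $p^n$, then $\ind\alpha=p^n$ and $\alpha\cup M^*=\cH(M)[p^n]$. In type {\rm (a)}:

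(i) $\alpha\cup V_+=\cH(M)[p^w]$;

(ii) $\ind\alpha=p^wcd$;

(iii) $\alpha\cup\cO_M^*$ consists of the classes $\eta$ such that $p^w\ord(\chi_P)\inv_P\eta=0$ for all places $P$.
\end{prop}

\proof In type (b) apply proposition \ref{symbol} to $p^{n-1}\alpha$ and use induction on $n$. Now let $M$ have type (a).

(i) Clearly $p^w$ kills $\alpha\cup V_+$. Let $w>0$. The tame classes form a divisible group, so $p^{w-1}\alpha$ is the sum of a tame class and a class of order $p$ which is not tame. The classes in $B_e$ are tame. Hence proposition \ref{symbol} gives $p^{w-1}(\alpha\cup V_+)=\cH(M)[p]$. As $\cH(M)$ is divisible, (i) follows.

(ii) Multiplication by $p$ lowers the index of a nonzero $p$-primary class, so $\ind\alpha\ge p^wcd$. Unramified extensions do not change $w$. For the opposite inequality we may therefore split $\tau$ by an unramified extension of degree $cd$, and assume $\tau=0$ and $w>0$.

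By proposition \ref{symbol} the class $p^{w-1}\alpha$ has a splitting field $L$ of degree $p$, which cannot be unramified. The group $\alpha_L\cup V_+$ contains $\res\cH(M)[p^w]$, which has exponent $p^{w-1}$ by lemma \ref{coh}(iv). So $w(\alpha_L)=w-1$ and $p^{w-1}\alpha_L=0$. We conclude by induction.

(iii) By (i), a class $\eta$ lies in $\alpha\cup\cO_M^*$ if and only if $p^w\eta$ lies in $\tau\cup\cO_M^*=\Br(\kappa(\chi)/\kappa)$. Apply the Hasse principle for the Brauer group. \qed

Hu \cite{Hu} proved the next proposition in type (a) for tame classes and for classes of period $p$. The method of passing to an extension in which $\lambda$ is a norm is that of \cite{PPS}.

\begin{prop}\label{norms}
Let $M$ have type {\rm (a)} or {\rm (b)}, let $\alpha\in\Br(M)\{p\}$ and $\lambda\in M^*$. If $\alpha\cup\lambda=0$, then $\lambda$ is a reduced norm of $\alpha$.
\end{prop}

\proof 1) Suppose that $\beta$ has order $p$ and $\beta\cup\lambda=0$. In type (a) suppose also that $\beta$ is not tame. Then $\ind\beta=p$, so $\lambda=N_{L/M}\mu$ for a splitting field $L$ of $\beta$ of degree $p$. By lemma \ref{coh}(iv), $\alpha_L\cup\mu=0$. So it suffices to prove the proposition for $\alpha_L$.

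In type (b) take for $\beta$ a multiple of $\alpha$ of order $p$, and use induction on the period. In type (a) we use induction on $w$.

2) Let $w=0$ and $\lambda=\pi^ku$. The hypothesis says that $k\tau_0=\chi\cup(\pm\bar u)$. So $\kappa(\chi)$ splits $k\tau_0$. Period equals index over a global field, hence $d\mid k$. A uniformizer of the division algebra has reduced norm of value $d$, so we may assume $k=0$.

Then $\chi\cup\bar\lambda=0$, and $\lambda$ is the norm of a unit $z$ of $M(\chi)$. Over $M(\chi)$ the class $\alpha$ is unramified. By the Hasse--Schilling theorem and Hensel's lemma, $z$ is a reduced norm. Hence so is $\lambda$.

3) Let $w>0$. We first find $\lambda_0$ with $\alpha\cup\lambda_0=0$ and $d\lambda_0\ne0$. Take an unramified splitting field $E$ of $\tau$ and a place of $\kappa$ which splits completely in the residue field of $E$. Some unit of $E$ has a norm $\lambda_1$ whose residue has a simple zero at this place. Then $d\lambda_1\ne0$ and $p^w\alpha\cup\lambda_1=0$. By proposition \ref{index}(i) we find $\lambda_0$ in $\lambda_1V_+$.

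If $d\lambda=0$, it suffices to treat $\lambda\lambda_0$ and $\lambda_0$. So we may assume that $\lambda$ belongs to a frame $\lambda,y$. Choose $\beta$ of order $p$ such that $p^{w-1}\alpha-\beta$ is tame. By lemma \ref{coh}(iii) we can add to $\beta$ a tame class $\psi\cup y$ so that $\beta\cup\lambda=0$. The field $L$ of step 1) then satisfies $w(\alpha_L)<w$. \qed

\section{The local theorem}

In this section we show that $SK_1$ is locally trivial on the space of valuations of $F$.

\begin{prop}\label{wildsk}
Let $M$ be as in section 3. Then $SK_1(D)=1$ for every central division algebra $D$ over $M$ whose degree is a power of $p$.
\end{prop}

\proof We use induction on the degree $p^n$, for all such $M$ at once. Let $\alpha$ be the class of $D$ and let $u\in SL_1(D)$. For $L$ and $b$ as in lemma \ref{h90} put $\xi=\alpha_L\cup b$.

In type (c), $b$ is a reduced norm and lemma \ref{h90}(ii) applies. In the other types, by the same lemma and proposition \ref{norms}, we have $[u]=1$ as soon as
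\begin{equation}\label{goal}
\xi\in\res(\alpha\cup M^*).
\end{equation}

1) Suppose that $M$ has type (b), or type (a) with $\tau=0$. Then $\alpha\cup M^*=\cH(M)[p^n]$ by proposition \ref{index}. In type (a) the field $L$ is not unramified, because it lowers the index. The class $\xi$ is killed by $\ind\alpha_L=p^{n-1}$. Hence
$$\cores\xi\in p\,\cH(M)[p^n]=\cores\res(\alpha\cup M^*),$$
and (\ref{goal}) follows from lemma \ref{coh}(iv).

2) From now on $M$ has type (a) and $\tau\ne0$. We show that $L$ can be taken unramified.

By proposition \ref{index}(ii), an unramified splitting field $E_0$ of $\tau$ of degree $cd$ embeds in $D$. Take a unit $z\in E_0$ with $\bar z\notin\kappa$. Then $z^{cd}/N_{E_0/M}z$ lies in $SL_1(D)$ and has residue different from $1$. So $SL_1(D)$ is generated by the elements with residue different from $1$, and we may assume $\bar u\ne1$.

If the residue field of $M(u)$ were purely inseparable over $\kappa$, the residue of $\Nrd u$ would be $\bar u^{p^n}\ne1$. So $M(u)$ contains a nontrivial unramified extension, and we apply lemma \ref{h90}(i) to it. Thus $L/M$ is unramified, with residue field $\kappa_L$. Multiplying $b$ by an element of $M^*$, we make it a unit.

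3) Suppose $\kappa_L\subset\kappa(\chi)$. We construct $\eta\in\alpha\cup\cO_M^*$ with $\res\eta=\xi$ by giving its local invariants $\eta_P$. Let $Q$ be a place of $\kappa_L$ above $P$.

If $P$ splits, put $\eta_P=\inv_Q\xi$. This does not depend on $Q$, as $\xi$ is invariant. If $P$ does not split, choose $\eta_P$ with $p\eta_P=\inv_Q\xi$, taking $0$ when possible. In this case $\ord\chi_P=p\ord\chi_Q$. In both cases $p^w\ord(\chi_P)\eta_P=0$, by proposition \ref{index}(iii) for $L$.

We have $p\sum\eta_P=\sum\inv_Q\xi=0$. So we can make the sum zero by adding an element killed by $p$ at one non-split place. The resulting class $\eta$ proves (\ref{goal}).

4) Suppose $\kappa_L\not\subset\kappa(\chi)$. Here we use an auxiliary extension, in the manner of \cite{Wa}, \cite{Pl} and \cite{Bh}. The field $L$ lowers the index and changes neither $w$ nor $c$, so $d>1$.

Let $S$ be a finite set of places of $\kappa$ containing those where $\tau_0$ has a nonzero invariant and those below the places where $\xi$ has one. A local field of characteristic $p$ has infinitely many cyclic extensions of degree $p$. By approximation of Artin--Schreier equations there is a cyclic extension $\kappa'/\kappa$ of degree $p$ whose completion at each $P\in S$ is a field not contained in the completion of $\kappa_L\kappa(\chi)$. Let $E/M$ be its unramified lift. Over $E$ the numbers $w$ and $c$ stay the same and $d$ is divided by $p$. So $SK_1(D_E)=1$ by induction.

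Each place $Q$ of $\kappa_L$ above $S$ has a unique extension $Q'$ to $\kappa_L\kappa'$, and $\ord\chi_{Q'}=\ord\chi_Q$. Define $\xi'\in\cH(LE)$ by $\inv_{Q'}\xi'=\inv_Q\xi$, with all other invariants zero. Extend $\sigma$ to $LE$ by the identity on $E$. Then $\xi'$ is $\sigma$-invariant and $\cores_{LE/L}\xi'=\xi$.

By proposition \ref{index}(iii), $\xi'=\alpha_{LE}\cup b'$ for some $b'$. By proposition \ref{norms}, $\sigma(b')/b'=\Nrd x'$ with $x'\in K_1(D_{LE})$. The element $\tr_{LE/E}x'$ lies in $SK_1(D_E)=1$, so $\tr_{LE/M}x'=1$. We may therefore divide the element $x$ of lemma \ref{h90} by $\tr_{LE/L}x'$. This replaces $b$ by $b/N_{LE/L}b'$ and $\xi$ by $0$, and (\ref{goal}) holds. \qed

\begin{theorem}\label{local}
Let $D$ be a central division algebra over $F$, and let $\cO$ be a valuation ring of $F$ dominating $R$. Every element of $SK_1(D)$ becomes trivial over the fraction field of the henselization $\cO^h$.
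\end{theorem}

\proof Let $\cO_1\supset\cO$ be the coarsening of rank one. Its henselization has fraction field $M\subset\Frac\cO^h$, so it suffices to work over $M$.

If $\cO_1$ does not dominate $R$, it is the local ring of a prime divisor, not contained in $Y$, on a model. The completion of $M$ is then a two-dimensional local field, and theorem \ref{mats} applies to it. An expression of our element as a product of elementary matrices is a solution of a system of polynomial equations. By \cite{Gr} a solution also exists over $M$.

Suppose that $\cO_1$ dominates $R$. We may assume that $D$ is $\ell$-primary. If $\ell=p$, adjoin $\zeta$ and use proposition \ref{wildsk}. If $\ell\ne p$, then $\cd_\ell M=\cd_\ell\kappa+\dim\Gamma/\ell\Gamma\le3$. When this number is at most $2$, lemma \ref{h90} and induction give $SK_1=1$. When it is $3$, we have $\dim\Gamma/\ell\Gamma\in\{1,2\}$. Soman \cite{So} proved that $SK_1$ of $\ell$-primary algebras vanishes over a Henselian field of residue characteristic different from $\ell$ with $\cd_\ell=3$ and $1\le\dim\Gamma/\ell\Gamma\le3$. \qed

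\section{Patches}

In this section we recall the patching method of Harbater, Hartmann and Krashen \cite{HH}, \cite{HHK}. We give proofs, because we need it in case (II) and with a parameter.

Let $X$ be a model. Choose a finite set $\mathcal P$ of closed points which meets every component of $Y$ and contains the singular points of $Y_{red}$. A {\it patch} $\xi$ is a point $P\in\mathcal P$ or a connected component $U$ of $Y\setminus\mathcal P$. Put
$$R_P=\widehat\cO_{X,P},\qquad R_U=\varprojlim\Gamma(U,\cO_X/\m^k\cO_X).$$
A {\it branch} at $P$ is a height one prime $\wp\supset\m R_P$ of $R_P$. It lies on a unique $U$. The completed localization $R_\wp$ of $R_P$ at $\wp$ contains both $R_P$ and $R_U$.

All these rings are $\m$-adically complete regular domains. We call their fraction fields $F_P$, $F_U$, $F_\wp$, and use the same subscripts for extension of scalars. The field $F_\wp$ is a two-dimensional local field. By weak approximation, $F_P$ is dense in the product of the $F_\wp$ over the branches at $P$. A family $(a_\xi)$ is {\it compatible} if $a_P=a_U$ at every branch.

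\begin{lemma}\label{cech}
(i) For a line bundle $\cL$ on $X$ consider
$$\partial:\bigoplus_\xi\cL_\xi\to\bigoplus_\wp\cL_\wp,\qquad(\partial a)_\wp=a_P-a_U.$$
Its kernel is $H^0(X,\cL)$. If $H^1(Y,\cL|_Y)=0$, then $\partial$ is surjective modulo $\m$.

(ii) Every finite subset of $F_\xi$ lies in $\cO(B)_\xi$ for some effective divisor $B$ on $X$. Hence every compatible family in $\prod F_\xi$ comes from $F$.
\end{lemma}

\proof (i) The curve $Y_k$ defined by $\m^k$ has no embedded points. The product of the rings $R_\wp/\m^k R_\wp$ over the branches at $P$ is the total ring of fractions of $\widehat\cO_{Y_k,P}$. So modulo $\m^k$ the map $\partial$ is the usual complex of principal parts, which computes $H^*(Y_k,\cL)$. Pass to the limit, using the theorem on formal functions.

(ii) It suffices to see that no height one prime $\mathfrak q$ of $R_\xi$ lies over the generic point of $X$. This is clear if $\mathfrak q\supset\m$. Otherwise $R_\xi/\mathfrak q$ is complete and is finite modulo $\m$. So it is a finite $R$-algebra of dimension one, and its fraction field cannot contain $F$ as an $R$-subalgebra. \qed

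For an $\m$-adically complete module $W$, let $W\ts$ be the module of power series in $s$ whose coefficients lie in $W$ and tend to zero.

\begin{lemma}\label{factor}
Let $A$ be an $F$-algebra with a finite basis $(e_i)$. Let $H$ be an effective divisor with no component in $Y$ and with $H^1(Y,\cO(H)|_Y)=0$. Put $\cF=\bigoplus\cO(H)e_i$, and fix $q\in R[s]$ and $N\ge1$.

If the coefficients of the polynomials $y_\wp\in A_\wp[s]$ are small enough, there are $x_\xi\in\m^N\cF_\xi\ts$ such that at every branch
$$1+qx_P=(1+qy_\wp)(1+qx_U).$$
\end{lemma}

\proof Define an $R$-linear map $\bigoplus\cF_\xi\ts\to\bigoplus\cF_\wp\ts$ by
$$x\mapsto(x_P-x_U-qy_\wp x_U)_\wp.$$
For small $y_\wp$ it is congruent to $\partial$ modulo $\m$. By lemma \ref{cech} and completeness it is surjective. It remains surjective after both sides are multiplied by $\m^N$. Take for $x$ a preimage of $(y_\wp)$. \qed

Such divisors $H$ exist. An effective divisor which has no component in $Y$ and meets every component of $Y$ is ample, and a large multiple of it will do.

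\begin{corol}\label{patch}
Let $G$ be a finite group scheme over $F$. The category of $G$-torsors over $F$ is equivalent to the category of families of $G$-torsors over the $F_\xi$ with isomorphisms over the $F_\wp$.
\end{corol}

\proof Let $g_\wp\in GL_r(F_\wp)$ be given. Multiplying on the left by elements of $GL_r(F_P)$, we make them close to $1$. Apply lemma \ref{factor} with $q=1$ and $N$ large, and put $s=0$. We get $g_\wp=g_Pg_U^{-1}$. Together with lemma \ref{cech}(ii), this gives the corresponding equivalence for finite-dimensional vector spaces. It respects tensor products, so it extends to finite algebras and to torsors. \qed

\begin{lemma}\label{model}
Let $u\in SK_1(D)$. There are a model $X$ and a set $\mathcal P$ such that $u$ is trivial in $K_1(D_\xi)$ for every patch $\xi$.
\end{lemma}

\proof Call a point $y\in Y$ good if $u$ dies over $\Frac\cO_{X,y}^h$. On a model dominating $X$, the points above a good point are good. If a generic point of $Y$ is good, then $u$ dies over the function field of an \'etale $X$-scheme which has a section over a dense open subset $U$ of that component. So all points of $U$ are good. The section lifts to $\operatorname{Spec}R_U$ when $U$ is small enough, so $u$ also dies over $F_U$.

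A valuation ring dominating $R$ is the union of the local rings at its centres on the models. By theorem \ref{local} one of these centres is good. On a given model, the valuations with a good centre form an open set for the constructible topology, and the space of valuations is compact in this topology. So finitely many models suffice. On a model dominating all of them every point of $Y$ is good. It remains to take $\mathcal P$ large enough. \qed

\begin{lemma}\label{divisor}
Let $E/F$ be a finite extension and $X$ a model. There is an ample effective divisor $H$, with no component in $Y$, all of whose components split completely in $E$.
\end{lemma}

\proof It suffices to find one such prime divisor through any given closed point $y$. The ring $\Lambda=\widehat\cO_{X,y}$ is finite over a subring $\Z_p[[t]]$. Over $\Frac\Z_p[[t]]$, the algebra $E\otimes_F\Frac\Lambda$ is defined by a monic separable polynomial $\Psi(t,Z)\in\Z_p[[t]][Z]$.

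Choose $t_0\in p\Z_p$ with $\Psi(t_0,Z)$ separable, and let $K/\Q_p$ be its splitting field. Choose $t_1$ close to $t_0$ with $\Q_p(t_1)=K$. Then $\Psi(t_1,Z)$ splits over $K$ into distinct linear factors. So a prime $\mathfrak q$ of $\Lambda$ above the kernel of $t\mapsto t_1$ splits completely in $E\otimes_F\Frac\Lambda$.

By the proof of lemma \ref{cech}(ii), $\mathfrak q$ lies over a prime divisor through $y$ which is not contained in $Y$. This divisor is finite over $R$, so its local ring at $y$ is already complete. Hence the completion of $F$ at the divisor equals the completion of $\Frac\Lambda$ at $\mathfrak q$. \qed

\section{Paths of matrices}

In this section we glue the local trivializations. Fix a nonzero integer $\delta$ divisible by $p$, and put $q=s(s-\delta)$. We write $\EL$ and $\St$ for the stable elementary and Steinberg groups \cite{Mi}.

\begin{defi}
A {\em loop} over an algebra $A$ is a matrix $g\in\EL(A[s])$ with $g(0)=g(\delta)=1$. A sequence of loops {\em converges} if the sizes and degrees of the matrices are bounded and the coefficients converge.
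\end{defi}

The relation between loops and $K_2$ used below is the one familiar from Karoubi--Villamayor $K$-theory. Approximation of rational curves at the branches is used for patching in \cite{CT}.

\begin{lemma}\label{loops}
Let $P\in\mathcal P$, and for each branch $\wp$ at $P$ let $g_\wp$ be a loop over $D_\wp$. There is a sequence of loops over $D_P$ which converges to $g_\wp$ for every $\wp$.
\end{lemma}

\proof The families $(g_\wp)$ with this property form a group. So we may assume that only one of the loops, $g=g_\wp$, differs from $1$. Call $g$ approximable if the lemma holds for it.

1) Let $g=h\,e_{ij}(qa)\,h^{-1}$, where $a\in D_\wp[s]$ and $h$ is a product of elementary matrices over $D_\wp[s]$. Approximate $a$ and the off-diagonal entries of these elementary matrices by polynomials over $D_P$ which tend to $0$ at the other branches. This shows that $g$ is approximable.

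2) For $a\in GL_k(D_\wp)$ define, using block elementary matrices and $t=s/\delta$,
$$w_{ij}(a)=e_{ij}(ta)e_{ji}(-ta^{-1})e_{ij}(ta),\qquad h_{ij}(a)=w_{ij}(a)w_{ij}(1)^{-1}.$$
If $a$ and $b$ commute, then $\omega(a,b)=[h_{12}(a),h_{13}(b)]$ is a loop. It depends continuously on $a,b$, and $\omega(1,1)=1$. The same word in the Steinberg group is a lift of this loop. Its value at $s=0$ is $1$, and its value at $s=\delta$ is the symbol $\{a,b\}\in K_2(M_k(D_\wp))=K_2(D_\wp)$.

Suppose that $a$ and $b$ are polynomials over $F_\wp$ in one matrix $y$. Approximate $y$ by matrices over $D_P$ which tend to $0$ at the other branches. Approximate the two polynomials by polynomials over $F_P$ which tend to $1$ at the other branches. This gives commuting pairs over $D_P$, so $\omega(a,b)$ is approximable.

Every element $\theta_E\{a,b\}$ is a symbol of this kind. Indeed, a simple $D_\wp\otimes_{F_\wp}E$-module is a direct summand of a free $D_\wp$-module. Let $a,b$ act as the identity on a complement. They then lie in a quotient of the \'etale algebra $E\times F_\wp$, which is generated by one element.

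3) For a general loop $g$ choose a lift $\tilde g\in\St(D_\wp[s])$ with $\tilde g(0)=1$. Then $\tilde g(\delta)\in K_2(D_\wp)$. By theorem \ref{mats} and step 2) we may assume $\tilde g(\delta)=1$. So $\tilde g$ dies in
$$\St(D_\wp[s]/(q))=\St(D_\wp)\times\St(D_\wp).$$
By the presentation of the Steinberg group, $\tilde g$ lies in the normal subgroup generated by the elements $x_{ij}(qa)$. Now apply step 1). \qed

\begin{prop}\label{path}
Let $u\in D^*$ be trivial in $K_1(D_\xi)$ for every patch $\xi$. Let $H$ be an ample effective divisor with no component in $Y$. There are integers $r,n$ with the following property.

For every $N$ there is $h\in M_r(D[s])$ such that $h(0)=1$, $h(\delta)=\operatorname{diag}(u,1,\ldots,1)$, and all coefficients of $\Nrd h-1$ lie in $H^0(X,\m^N\cO(nH))$.
\end{prop}

\proof 1) Write $u$ as a product of elementary matrices over $D_\xi$, and multiply their off-diagonal entries by $s/\delta$. This gives $f_\xi\in\EL(D_\xi[s])$ with $f_\xi(0)=1$ and $f_\xi(\delta)=u$. At each branch $f_P^{-1}f_U$ is a loop.

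By lemma \ref{loops} we can multiply each $f_P$ on the right by a loop so that $f_P^{-1}f_U=1+qy_\wp$, with $y_\wp$ as small as we wish. All the matrices stay in $A[s]$ or its scalar extensions, where $A=M_r(D)$ and $r$ does not depend on the precision.

Replacing $H$ by a multiple, assume $H^1(Y,\cO(H)|_Y)=0$. Choose a basis $e_1=1,e_2,\ldots$ of $A$. Since $H$ is ample, we can rescale $e_2,e_3,\ldots$ so that the coefficients of the form $\Nrd(\sum z_ie_i)$ have poles only along $H$. Say they lie in $H^0(X,\cO(n_0H))$. Put $n=n_0+\deg A$.

2) Given $N$, make the $y_\wp$ small enough for lemma \ref{factor}. The series $f_\xi(1+qx_\xi)$ then form a compatible family. By lemma \ref{cech}(ii) there is a divisor $B$ such that they lie in $\bigoplus_i\cO(B)_\xi e_i\ts$. By lemma \ref{cech}(i) they come from one series $f$ with coefficients in the finite $R$-module
$$W=\bigoplus_iH^0(X,\cO(B))e_i.$$
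The submodules $H^0(X,\m^k\cO(B))$ define the $\m$-adic topology on $H^0(X,\cO(B))$, by the theorem on formal functions. So $f\in W\ts$.

3) We now replace $f$ by a polynomial. Let $W_\xi\subset A_\xi$ be the finite $R$-module generated by $1$ and the products of the coefficients of $f_\xi^{-1}$ with $W$. Put $W'_\xi=W_\xi\cap\m^N\cF_\xi$.

The series $qx_\xi=f_\xi^{-1}f-1=\sum z_js^j$ lies in $W_\xi\ts$. The $j$-th coefficient of $x_\xi$ is $\sum_{k\ge0}\delta^kz_{j+k+2}$, so $x_\xi\in W_\xi\ts$. By the Artin--Rees lemma, $x_\xi\in W'_\xi\ts$.

Consider the homogeneous linear system
$$f_\xi^{-1}h=g+qx'_\xi\qquad\text{for all }\xi,$$
with unknowns $h\in W[s]$, $g\in R[s]$ and $x'_\xi\in W'_\xi[s]$. Its solutions form the kernel of a map of finite $R[s]$-modules. The triple $(f,1,(x_\xi))$ is a solution after $\m$-adic completion. Completion is exact, so there is a polynomial solution with $g\in1+\m^NR[s]$.

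Since $g(\delta)-g(0)\in\delta\m^N$, the linear polynomial with values $g(0)^{-1}$ at $0$ and $g(\delta)^{-1}$ at $\delta$ lies in $1+\m^NR[s]$. Multiplying the solution by it, we get $g(0)=g(\delta)=1$. Then $h(0)=1$, $h(\delta)=u$ and
$$f_\xi^{-1}h\in1+\m^N\cF_\xi[s].$$
As $\Nrd f_\xi=1$, the coefficients of $\Nrd h-1$ lie in $\m^N\cO(nH)_\xi$ for all $\xi$. Lemma \ref{cech}(i) finishes the proof. \qed

\section{Suslin's conjecture}

We can now prove theorem \ref{main}.

\medskip
\proof Let $u\in SL_1(D)$. The field $F$ contains finitely many roots of unity. Let $m$ be their number multiplied by $\deg D$.

1) It suffices to show that $[u]$ is an $m$-th power in $K_1(D)$. Indeed, if $[u]=y^m$, then $\Nrd y$ is a root of unity. So $y^{m/\deg D}$ lies in $SK_1(D)$, and $y^m=1$.

2) Put $\delta=p^3m$. Choose a finite splitting field $E$ of $D$, a model $X$ as in lemma \ref{model}, and a divisor $H$ as in lemma \ref{divisor}. Let $n$ be given by proposition \ref{path}.

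The residue field of each component $H_i$ of $H$ is a local field. So $H_i$ determines a valuation of rank two dominating $R$, and $E$ splits completely over its henselization. As in lemma \ref{model}, there is a model $X'$ dominating $X$ such that $E$ splits completely over each $F_{P_i}$. Here $P_i$ is the unique point at which the strict transform of $H_i$ meets the closed fibre of $X'$.

From now on we use patches on $X'$, with all the $P_i$ among the chosen points. We call the patches other than the $P_i$ {\it ordinary}. For large $N$, the sections of $\m^N\cO(nH)$ are regular on $X'$ outside the strict transform of $H$. Take $h$ as in proposition \ref{path} for such an $N$. Then $\Nrd h\in R_\xi[s]$ for every ordinary patch.

3) By Higman's linearization trick, $h$ can be brought to the form $1-sC$ by adding an identity block and making elementary transformations over $D[s]$. Here $C$ lies in a matrix algebra $A$ over $D$. We have $[1-\delta C]=[u]$ and $\Nrd(1-sC)=\Nrd h$. So $C$ is integral over $R_\xi$ for every ordinary $\xi$.

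Unipotent matrices are trivial in $K_1$, so we may replace $C$ by its semisimple part. Then $L=F[C]$ is an \'etale algebra. Put $a=1-\delta C\in L^*$, and let $\nu:R_{L/F}\mathbb G_m\to\mathbb G_m$ be the restriction of the reduced norm of $A$. Thus $\nu(a)=1$.

The number $\binom{1/m}{k}\delta^k$ is divisible by $p^{2k+1}$ in $\Z_p$ for $k\ge1$. So for ordinary $\xi$ the series
$$y_\xi=\sum_{k\ge0}\binom{1/m}{k}(-\delta C)^k$$
converges in the finite $R_\xi$-algebra $R_\xi[C]$, and $y_\xi^m=a$. The element $\nu(y_\xi)$ is a root of unity in $1+p^3R_\xi$, so it equals $1$. The $y_\xi$ agree at the branches between ordinary patches.

4) Let $G$ be the kernel of $\nu:R_{L/F}\mu_m\to\mu_m$. The equations $y^m=a$, $\nu(y)=1$ define a $G$-torsor $\mathcal T$ over $F$. The points $y_\xi$ trivialize it compatibly on all ordinary patches.

Put $G'=R_{E/F}G_E$. Since $E$ splits over $F_{P_i}$, the norm map $G'\to G$ has a homomorphic section $j_i$ over $F_{P_i}$. Take the trivial $G'$-torsor on each ordinary patch and the torsor $j_{i*}\mathcal T$ at $P_i$. At a branch of $P_i$ lying on $U$, glue them by the image of the point $y_U$. At the other branches glue by the identity. Corollary \ref{patch} gives a $G'$-torsor over $F$, and shows that its image under the norm map is $\mathcal T$.

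So the class of $\mathcal T$ is the corestriction of a class in $H^1(E,G)$. Let $z\in(L\otimes E)^*$ represent the image of the latter in
$$H^1(E,R_{L/F}\mu_m)=(L\otimes E)^*/(L\otimes E)^{*m}.$$
Then
$$\nu(z)\in E^{*m},\qquad N_{L\otimes E/L}(z)\in aL^{*m}.$$

5) The algebra $A_E$ is split, so $\Nrd:K_1(A_E)\to E^*$ is an isomorphism. Hence $[z]$ is an $m$-th power in $K_1(A_E)$. In an $F$-basis of $E$, the element $z$ acts on the $A$-module $A_E$ by a matrix over $L$ with determinant $N_{L\otimes E/L}(z)$. So $\tr_{E/F}[z]=[N_{L\otimes E/L}(z)]$. It follows that $[u]=[a]$ is an $m$-th power in $K_1(A)=K_1(D)$. By step 1), $[u]=1$. \qed

{\bf Remark.} Two questions are left open here.

i) Can lemma \ref{loops} be proved directly? It needs only that $K_2(D_\wp)$ is generated by the symbols of its step 2), which is less than theorem \ref{mats} says.

ii) Does $SK_1$ vanish for algebras of $p$-power degree over the function field of a surface over a finite field of characteristic $p$? Our gluing argument needs a complete base ring and does not apply there.

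\end{document}
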